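\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sem}{\setminus}
\newcommand{\rt}{\rightleftharpoons}
\newcommand{\mlp}{\mu^{\mathrm{lp}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\cp}{cap}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

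\begin{document}
\title{LERW Loop Measures in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the loop-erased random walk (LERW) measure on self-avoiding cycles of $\Z^3$ has a scaling limit in the natural parametrization. The limit is a M\"obius invariant $\sigma$-finite measure on simple loops in $\R^3$, and it is characterized by an identity for the periods of closed one-forms. Rooting the loops by their Minkowski content, as Zhan did for SLE loops, we derive three consequences. First, the two- and three-point functions have the form predicted by conformal field theory. Second, Lawler's infinite two-sided LERW on $\Z^3$ converges to a self-similar process with stationary increments and inversion invariant trace. Third, the lengths of the loops erased from a random walk, and of the cycle formed by adding an edge to the uniform spanning tree, have the power-law tails predicted by Dhar and Dhar, with convergent prefactors.
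\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Overview}
Conformally invariant measures on simple loops are well understood in the plane. Werner \cite{Wer} constructed the measure with central charge $0$, and Kontsevich and Suhov \cite{KS} conjectured that there is one for each central charge at most $1$. The measure belonging to loop-erased random walk (LERW) was obtained as a scaling limit by Kassel and Kenyon \cite{KK} and by Benoist and Dub\'edat \cite{BD}.

Zhan \cite{Zhan} then constructed SLE$_\kappa$ loop measures for all $\kappa\in(0,8)$. His idea is that a loop becomes tractable once it carries roots. With two roots sampled from its Minkowski content, the loop is a two-sided whole-plane SLE, and the unrooted measure is recovered by dividing by the total weight of the roots. Moving a root along the curve then gives the space-time homogeneity conjectured by Lawler, and the stationarity of the increments of the two-sided curve.

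In three dimensions there is no Loewner equation, but much is known about LERW between two ends. Kozma \cite{Koz} proved that it has a scaling limit. Sapozhnikov and Shiraishi \cite{SS} showed that the limit is a simple arc, and Shiraishi \cite{Shi} proved the existence of the growth exponent $\beta\in(1,5/3]$. Convergence in the natural parametrization is due to Li and Shiraishi \cite{LS2}, and this parametrization was identified with Minkowski content by Hern\'andez-Torres, Li and Shiraishi \cite{HLS}. Recently Cai, Li and Shiraishi \cite{CLS}, using the Green's function test of Cai \cite{Cai}, characterized the limit through the Brownian loop soup and deduced its inversion invariance.

We are concerned with the three-dimensional objects that have no ends. The first is the LERW measure on cycles. The second is the infinite two-sided LERW, which Lawler \cite{Law} constructed on the lattice. The third is the loop erased at a typical step of a random walk. Dhar and Dhar \cite{DD} related it to the cycle formed by adding an edge to the uniform spanning tree, and predicted in 1997 that it has length $n$ with probability of order $n^{-1-2/\beta}$. (Other tail exponents of this tree are studied in \cite{LLS}.) To our knowledge, no scaling limit was known for any of the three. Each arises from LERW by conditioning on an event whose probability vanishes with the mesh, so the theorems for arcs do not apply directly. This paper establishes all three limits.

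\subsection{Main results}
Let $G$ be the Green's function of simple random walk on $\Z^3$. To an oriented self-avoiding cycle $\eta$ with $|\eta|$ edges we give the weight
\begin{equation}\label{lambda}
\lambda(\eta)=6^{-|\eta|}\det\big(G(x,y)\big)_{x,y\in\eta}.
\end{equation}
For a self-avoiding path, the same expression is the usual LERW weight. Let $\lambda^\delta$ be the corresponding measure on cycles of $\delta\Z^3$, with each edge traversed in time $\delta^\beta$. The weights are not renormalized. Let $\mlp$ be the Brownian loop measure in $\R^3$, and let $\Lambda(A,A')$ be the $\mlp$-mass of the loops that meet both $A$ and $A'$. The following summarizes Theorems \ref{unrooted}, \ref{rooted} and \ref{twosided}.

\begin{Theorem}\label{main}
As $\delta\to0$, $\lambda^\delta$ converges to a nonzero $\sigma$-finite measure $\mu^0$ on simple loops in $\R^3$, parametrized by their $\beta$-dimensional Minkowski content. It has the following properties.
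\begin{enumerate}[label=(\roman*)]
\item ({\bf M\"obius invariance}) Up to time change, $\mu^0$ is preserved by every M\"obius transformation of $\R^3\cup\{\infty\}$.
\item ({\bf Characterization}) As a measure on Jordan curves, $\mu^0$ is the only one such that, for every bounded open set $D$ and every smooth closed one-form $a$ on $D$,
\begin{equation}\label{period}
\int_{\{\xi\subset D\}}\Big(\oint_\xi a\Big)^2e^{-\Lambda(\xi,D^c)}\,\mu^0(d\xi)=\int_{\{\omega\subset D\}}\Big(\oint_\omega a\Big)^2\mlp(d\omega).
\end{equation}
\item ({\bf Correlation functions}) For $k\ge2$, the functions $\delta^{k(\beta-3)}\lambda^\delta\{\eta:z_1,\dots,z_k\in\eta\}$ converge as measures on $k$-tuples of distinct points. For $k=2,3$ the limits have densities
\[
\frac{C_2}{|z_1-z_2|^{2(3-\beta)}},\qquad \frac{C_3}{(|z_1-z_2|\,|z_2-z_3|\,|z_3-z_1|)^{3-\beta}},\qquad C_2,C_3\in(0,\infty).
\]
\item ({\bf Two-sided curve}) Rooted at $0$ and $\infty$, the loop is a self-similar process of index $1/\beta$ with stationary increments and inversion invariant trace. This process is the scaling limit of the infinite two-sided LERW.
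\end{enumerate}
\end{Theorem}

Let $\ell-1$ be the distance in the uniform spanning tree of $\Z^3$ between $0$ and a lattice neighbor of $0$. Thus $\ell$ is the length of the cycle formed by adding the edge between them. Let $E_n(t)$ be the expected number of cycles of length at least $n$ that are erased during the first $t$ steps of a simple random walk.

\begin{Theorem}\label{tail}
There is $C_*\in(0,\infty)$ such that, as $n\to\infty$,
\[
\PP[\ell\ge n]\sim C_*\,n^{1-2/\beta},\qquad \lim_{t\to\infty}\frac{E_n(t)}t\sim\Big(1-\frac\beta2\Big)C_*\,n^{-2/\beta}.
\]
\end{Theorem}

This is the Dhar--Dhar law in cumulative form; we do not prove a local limit theorem for $\PP[\ell=n]$. The proof also gives the scaling limit of the cycle conditioned on $\ell\ge n$.

We use Zhan's method of adding and removing roots twice. In \cite{Zhan} the two-sided curve is the starting point, whereas here it has to be constructed. We therefore begin with a different root, the vertex at which a random walk closes the cycle. Removing this root gives an exact formula for $\lambda$ (Lemma \ref{root}). The formula yields the lattice version of (\ref{period}), and it lets us transfer the regularity of LERW arcs to cycles. The limit is identified from (\ref{period}) by the Green's function test of \cite{Cai,CLS}. We then root the limit by Minkowski content, following \cite[Section 4]{Zhan} in the reverse direction, and arrive at the two-sided curve and at Theorem \ref{tail}.

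Section \ref{Prelim} states the results that we quote. Section \ref{Lattice} treats rooted cycles on the lattice, and Section \ref{Compact} proves compactness. The unrooted measure is constructed in Section \ref{Unrooted}, and the rooted measures in Section \ref{Rooted}. Section \ref{Tails} proves Theorem \ref{tail}. A multi-point estimate is proved in the appendix.

\section{Preliminaries}\label{Prelim}
\subsection{Symbols and notation}
We write $B(z,r)$ for an open ball, $B_r=B(0,r)$, and $B(K,r)$ for the $r$-neighborhood of a set $K$. The integral of $f$ against a measure $\mu$ is $\mu[f]$, and $\phi(\mu)$ is the pushforward under $\phi$. The local scale factor of a M\"obius transformation $\phi$ is $|\phi'|$. Let $\iota(z)=z/|z|^2$.

A curve $\xi:[0,T]\to\R^3$ is identified with the point $(T,\xi(T\cdot))$ of the Polish space $[0,\infty)\times C([0,1],\R^3)$. A rooted loop is a curve with $\xi(0)=\xi(T)$, extended periodically. We put $\T_t\xi=\xi(t+\cdot)-\xi(t)$. Unrooted loops are rooted loops modulo time shifts, with the quotient metric. Let $\Omega_{r,R}$ be the set of loops in $B_R$ with diameter at least $r$. Measures on loops \emph{converge locally} if the integrals converge for every bounded continuous function that vanishes outside some $\Omega_{r,R}$. The period $a(\xi)=\oint_\xi a$ of a closed one-form along a continuous loop is defined through local primitives. It is locally constant in $\xi$.

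A walk $\omega$ in $\Z^3$ with $|\omega|$ steps has weight $p(\omega)=6^{-|\omega|}$. A closed walk has $|\omega|\ge1$ and ends where it starts. A cycle is a closed walk with no other repeated vertex, taken modulo its starting point; cycles of length $2$ are allowed. The random walk loop measure gives mass $m(\omega)=p(\omega)/|\omega|$ to each closed walk. Let $m_D(A)$ and $m_D(A,A')$ be the masses of the closed walks in $D$ that meet $A$, respectively both $A$ and $A'$. Let $F_D(A)=e^{m_D(A)}$, and let $G_D$ be the Green's function in $D$. We omit $D$ when $D=\Z^3$. A superscript $\delta$ refers to the lattice $\delta\Z^3$.

We recall from \cite[Chapter 9]{LL} that, for finite $A,A'\subset D$,
\[
F_D(A)=\det(G_D(x,y))_{x,y\in A},\qquad F_D(A\cup A')=F_D(A)F_{D\sem A}(A'\sem A),
\]
and that the walks in $D$ with loop-erasure $\gamma$ have total weight $p(\gamma)F_D(\gamma)$. These facts hold for any positive weights on oriented edges for which the sums converge. For a cycle $\eta\subset D$, let
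\begin{equation}\label{restr}
\lambda_D(\eta)=p(\eta)F_D(\eta)=\lambda(\eta)e^{-m(\eta,D^c)}.
\end{equation}

The letter $S$ denotes simple random walk. For a finite lattice set $A$, let $\Cp(A)=\sum_{x\in A}\PP^x[S[1,\infty)\cap A=\emptyset]$. For compact $K\subset\R^3$, let $\cp(K)$ be the Newtonian capacity, normalized as $\frac{2\pi}3\lim_{|y|\to\infty}|y|\,\PP^y[\text{Brownian motion hits }K]$.

\subsection{Random walk loops and Brownian loops}
By \cite[Lemma 2.7]{CS},
\begin{equation}\label{big}
m(B_r,B_R^c)\le Cr/R,\qquad R\ge2r\ge2.
\end{equation}
Let $N_r(\omega)$ be the least number of consecutive pieces of diameter at most $r$ into which $\omega$ can be cut. For $r\ge2$, $L\ge1$ and $k\ge0$,
\begin{equation}\label{pieces}
m\big[N_r^k;\ \omega\subset B_{Lr},\ \diam\omega>r\big]\le C(L,k).
\end{equation}
To see this, split a closed walk of $n$ steps into halves. The half with the larger value of $N_{r/2}$ has diameter greater than $r/2$. Bound the weight of the other half by the heat kernel killed outside $B_{Lr}$. Each starting point then contributes at most $C\sum_n n^{-5/2}(1+n/r^2)^k\exp(-cr^2/n-cn/(Lr)^2)\le C(L,k)r^{-3}$.

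Give each step of a closed walk on $\delta\Z^3$ the duration $\delta^2/3$. The last bound, the local central limit theorem and the invariance principle for bridges give the standard fact that $m^\delta$ converges locally to
\[
\mlp=\int_{\R^3}\int_0^\infty (2\pi t)^{-3/2}\,\PP^{z,z,t}\,\frac{dt}t\,dz,
\]
where $\PP^{z,z,t}$ is the law of the Brownian bridge of duration $t$. In particular $\Lambda$ also satisfies a bound of the form (\ref{big}), and $\Lambda(K,E)<\infty$ when $K$ is compact, $E$ is closed and $K\cap E=\emptyset$. For such $K$ and $E$, if $A_n\subset\delta_n\Z^3$ tends to $K$ in the Hausdorff metric and $\delta_n\to0$, the portmanteau theorem and (\ref{big}) give
\begin{equation}\label{usc}
\limsup_n m^{\delta_n}(A_n,E)\le\Lambda(K,E).
\end{equation}
As a measure on unrooted loops modulo time change, $\mlp$ is M\"obius invariant \cite[Lemma 4.1]{JL}.

Let $\Lambda_D$ be defined like $\Lambda$, using only loops in $D$. The next proposition is the continuum probe identity of Cai, Li and Shiraishi \cite{CLS} at intensity one. Its discrete and planar forms are due to Cai \cite{Cai}. Here Green's functions are Brownian, and $G_{D\sem K}(x,y)=0$ unless $x$ and $y$ lie in the same component of $D\sem K$.

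\begin{Proposition}\label{probe}
Let $D\subset\R^3$ be a bounded connected Lipschitz domain, and let $(x_i,y_i)$, $1\le i\le k$, be pairs of distinct points of $D$, with repeated pairs allowed. There is a random compact set $H\subset\overline D$ such that, for every compact $K\subset D$,
\[
\EE\big[\one_{\{H\cap K=\emptyset\}}e^{-\Lambda_D(K,H)}\big]=\prod_{i=1}^k\frac{G_{D\sem K}(x_i,y_i)}{G_D(x_i,y_i)}.
\]
\end{Proposition}

\subsection{LERW and Minkowski content measure}
The constant $c_0>0$ in the following definition is fixed by Proposition \ref{LERW} (i).

\begin{Definition}
A closed set $K\subset\R^3$ has \emph{content measure} $\M_K$ if $\M_K$ has no atoms and, on the complement of some finite set, the measures $c_0r^{\beta-3}\one_{B(K,r)}(z)\,dz$ converge vaguely to $\M_K$ as $r\to0$. A simple arc or simple loop is \emph{natural} if its occupation measure is the content measure of its trace.
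\end{Definition}

The content measure is determined by $K$, and a set that has one has zero volume. Subarcs of natural arcs are natural. A natural unrooted loop is determined by its trace and orientation. Near each point other than its pole, a M\"obius transformation $\phi$ is a similarity composed with a map whose bi-Lipschitz constant is close to $1$. Hence, as in \cite[Section 2.3]{Zhan},
\begin{equation}\label{cov}
\M_{\phi(K)}=\phi\big(|\phi'|^\beta\,\M_K\big).
\end{equation}
Images of natural curves will always be given their natural parametrization.

\begin{Proposition}\label{LERW}
Fix $R>0$. Let $\gamma^\delta$ be the loop-erasure of a simple random walk on $\delta\Z^3$ from $0$ to its first exit from $B_R$, with time $\delta^\beta$ per edge.
\begin{enumerate}[label=(\roman*)]
\item As $\delta\to0$, $\gamma^\delta$ converges in law to a natural simple arc that meets $\partial B_R$ only at its last point.
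\item There are $b,C>0$ such that, for all $\delta\le R$ and $\eps>0$, the following holds with probability at least $1-C\eps$. From every lattice point of $B_R$ within distance $\eps^2R$ of $\gamma^\delta$, an independent walk hits $\gamma^\delta$ before moving distance $\sqrt\eps R$ with probability at least $1-\eps^b$.
\item Stop a simple random walk and an independent infinite LERW on $\Z^3$, both started at $0$, when they leave $B_r$. The probability that the first avoids the second after time $0$ is at most $Cr^{\beta-2}$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Part (ii) is \cite[Theorem 3.1]{SS}. The probability in (iii) is comparable to the escape probability $\mathrm{Es}(r)$ by \cite[Section 6]{Shi}, and $\mathrm{Es}(r)\asymp r^{\beta-2}$ by \cite{LS1}.

In (i), the convergence and the simplicity are proved in \cite{SS,LS2,HLS}. Take $R=1$, and let $K$ and $M$ be the trace and occupation measure of the limit. By \cite[Theorem 1.1]{HLS} there is $c_0$ such that a.s.\ $c_0r^{\beta-3}\mathrm{Vol}(B(K\cap V,r))\to M(V)$ for every dyadic box $V\subset B_1$ that is small compared with its distance to $\{0\}\cup\partial B_1$. Let $M'$ be a vague limit point in $B_1\sem\{0\}$ of the measures in the definition. Then $M'(\overline V)\ge M(V)$, while covering by small boxes gives $M'\le M$. The mean of $M$ has a density \cite{HLS}, so $M$ a.s.\ charges no dyadic plane. Thus $M'=M$.
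\end{proof}

The following consequence of \cite[Theorem 1]{Law} is used only for the last assertion of Theorem \ref{twosided}. A lattice set is called simply connected if it and its complement are connected. The \emph{$r$-arms} of a self-avoiding path through $0$ are its two parts from $0$ to the first exit from $B_r$ in each direction.

\begin{Proposition}\label{Lawler}
Let $(Z_j)_{j\in\Z}$ be the infinite two-sided LERW on $\Z^3$. There are $b,C>0$ with the following property. Let $A$ be a finite simply connected set containing $B_R\cap\Z^3$, and let $x\ne y\in\partial A$. Among the self-avoiding paths from $x$ to $y$ in $A$ that visit $0$, assumed to exist, choose $\sigma$ with probability proportional to $p(\sigma)F_A(\sigma\cap A)$. For $1\le r\le R$, the laws of the $r$-arms of $\sigma$ and of $Z$ are within total variation distance $C(r/R)^b$.
\end{Proposition}

\subsection{Hittable sequences}
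\begin{Definition}
Let $\delta_n\to0$, and let $A_n\subset\delta_n\Z^3$ converge to a compact set $K$ in the Hausdorff metric. The sequence is \emph{hittable} if, for every $x\in K$ outside a finite exceptional set and every $\rho>0$,
\[
\lim_{\eps\to0}\limsup_{n\to\infty}\sup_{|y-x|\le\eps}\PP^y[S\text{ leaves }B(x,\rho)\text{ before hitting }A_n]=0.
\]
\end{Definition}

A compact set is \emph{locally nonpolar} if every open ball that meets it does so in a nonpolar set.

\begin{Lemma}\label{hit}
If $A_n\to K$ is hittable, then $\delta_n\Cp(A_n)\to\cp(K)$, and
\begin{equation}\label{lsc}
\liminf_n m^{\delta_n}(A_n,U)\ge\Lambda(K,U)\quad\text{for every open }U.
\end{equation}
If $K$ has no isolated points, it is also locally nonpolar.
\end{Lemma}
\begin{proof}
We use time $\delta_n^2/3$ per step. Let $K'\subset K$ be compact and free of exceptional points, and let $s,\theta>0$. By compactness there is an open set $V\supset K'$ such that, for large $n$, the walk from any point of $V$ hits $A_n$ within time $s$ with probability at least $1-\theta$.

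Up to time $t-s$, a random walk bridge of duration close to $t$ has density at most $C(s,t)$ with respect to the free walk. So the probability that it enters $V$ before time $t-2s$ and misses $A_n$ is at most $C(s,t)\theta$. Entering $V$ and meeting $U$ are open conditions. Hence the lower limit of the probability that the bridge meets both $A_n$ and $U$ is at least the probability that the Brownian bridge meets $K'$ before $t-2s$ and meets $U$, minus $C(s,t)\theta$. Let $\theta\to0$, then $s\to0$, and let $K'$ increase. Since points are polar, Fatou's lemma in the root and the duration gives (\ref{lsc}).

The same argument for the free walk gives $\liminf\PP^{y_n}[S\text{ hits }A_n]\ge\PP^y[\text{Brownian motion hits }K]$ when $y_n\to y\notin K$. The matching upper bound follows from the invariance principle and transience. By the last exit decomposition and $G(0,z)\sim3/(2\pi|z|)$, the left probability equals $3\delta_n\Cp(A_n)(2\pi|y|)^{-1}(1+O(1/|y|)+o(1))$. Letting $|y|\to\infty$ gives the convergence of capacities.

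Finally, let $x\in K$ be non-exceptional. By the invariance principle, Brownian motion from any point close enough to $x$ hits $K\cap\overline{B(x,\rho)}$ with probability at least $1/2$. So this set is nonpolar.
\end{proof}

\section{Rooted Cycles on the Lattice}\label{Lattice}
We perform loop-erasure one step at a time. When a walk steps onto a vertex $x$ of its current loop-erasure, a cycle $\eta\ni x$ is removed, and we say that $\eta$ is \emph{erased at} $x$. Let $n_{\eta,x}(\omega)$ count these events along $\omega$, and let $n_\eta=\sum_xn_{\eta,x}$. For finite $D$, define a measure on rooted cycles by
\begin{equation}\label{rootdef}
\lambda_D(\eta,x)=\sum_{\omega\subset D\text{ closed}}m(\omega)\,n_{\eta,x}(\omega).
\end{equation}

\begin{Lemma}\label{root}
Let $D\subset\Z^3$ be finite.
\begin{enumerate}[label=(\roman*)]
\item We have $\sum_{x\in\eta}\lambda_D(\eta,x)=\lambda_D(\eta)$, and $\lambda_D(\eta,x)$ is unchanged when $\eta$ is reversed.
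\item If $a$ is an antisymmetric function on oriented edges, extended additively to walks, then
\begin{equation}\label{dperiod}
\sum_{\eta\subset D}\lambda_D(\eta)\,a(\eta)^2=\sum_{\omega\subset D\text{ closed}}m(\omega)\,a(\omega)^2.
\end{equation}
\end{enumerate}
\end{Lemma}

\begin{Remark}
Part (i) is a form of the known relation between loop soups and the cycles removed in Wilson's algorithm \cite{Wil,LeJ}. Part (ii) is the second order term of Forman's determinant formula \cite{For}, which also underlies \cite{KK,BD}. We give a proof that keeps track of the root.
\end{Remark}

\begin{proof}[Proof of Lemma \ref{root}]
Replace $p$ by general positive edge weights $q$, and mark the resulting quantities with a superscript $q$. For $x\in\eta$, let $h^q(v,x)$ be the weight of the walks in $D$ from $v$ to $x$ that meet $\eta$ only at their last vertex. The last step of a walk from $v$ erases $\eta$ at $x$ exactly when the preceding loop-erasure is a self-avoiding path $\gamma$ from $v$ to $x$ with $\gamma\cap\eta=\{x\}$, followed by $\eta$ without its last edge, and the step is along that edge. Such walks have total weight
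\begin{equation}\label{lasso}
\sum_\gamma q(\gamma)q(\eta)F^q_D(\gamma\cup\eta)=\lambda^q_D(\eta)\sum_\gamma q(\gamma)F^q_{D\sem\eta}(\gamma\sem\{x\})=\lambda_D^q(\eta)\,h^q(v,x).
\end{equation}
Continuing the walk back to $v$ and summing over $v$ gives
\begin{equation}\label{closed}
\sum_{\omega\subset D\text{ closed}}q(\omega)\,n_{\eta,x}(\omega)=\lambda^q_D(\eta)\sum_vh^q(v,x)\,G^q_D(x,v).
\end{equation}
The sum of $h^q(v,x)G^q_D(x,v)$ over $v$ and $x$ is the weight of the closed walks in $D$ that meet $\eta$, plus $|\eta|$ for the walks with no steps. With $sq$ in place of $q$, this is $s\frac d{ds}\log\lambda_D^{sq}(\eta)$. Integrating against $ds/s$ over $(0,1)$, we get
\begin{equation}\label{unweight}
\sum_{\omega\subset D\text{ closed}}\frac{q(\omega)}{|\omega|}\,n_\eta(\omega)=\lambda_D^q(\eta).
\end{equation}
The case $q=p$ is the first claim of (i). For $q=sp$, the right side of (\ref{closed}) does not depend on the orientation of $\eta$, and the same integration gives the second claim.

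Now take $q=pe^{\theta a}$. The sums converge for small $|\theta|$ because $D$ is finite. Differentiate (\ref{unweight}) at $\theta=0$. The derivative of $F_D^q(\eta)$ vanishes, since $m$ is invariant under reversal. Thus $\sum_\omega m(\omega)a(\omega)n_\eta(\omega)=\lambda_D(\eta)a(\eta)$. Multiply by $a(\eta)$ and sum over $\eta$. Every step of a closed walk is eventually erased, so $\sum_\eta n_\eta(\omega)a(\eta)=a(\omega)$, and (ii) follows.
\end{proof}

For a cycle, $N_r(\eta)$ denotes the minimum over the choices of starting point.

\begin{Lemma}\label{count}
At most $N_r(\omega)$ cycles of diameter greater than $2r$ are erased from a walk $\omega$, and each erased cycle satisfies $N_r(\eta)\le N_r(\omega)$. Consequently, for $r\ge2$, $L\ge 1$ and $k\ge0$,
\begin{equation}\label{mass}
\lambda\big[N_r^k;\ \eta\subset B_{Lr},\ \diam\eta>2r\big]\le C(L,k).
\end{equation}
\end{Lemma}
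\begin{proof}
Cut $\omega$ into $N_r(\omega)$ pieces, and label each step by the number of its piece. Labels are nondecreasing along the current loop-erasure, and hence along each erased cycle. This gives $N_r(\eta)\le N_r(\omega)$. A cycle of diameter greater than $2r$ carries at least three labels. When it is erased, every remaining edge with one of its intermediate labels is removed, and no later step has such a label. So each label is intermediate for at most one erased cycle, which proves the first claim.

By (\ref{restr}) and (\ref{big}), $\lambda\le C\lambda_{B_{2Lr}}$ on cycles in $B_{Lr}$. Now (\ref{mass}) follows from Lemma \ref{root} (i) and (\ref{pieces}) with exponent $k+1$.
\end{proof}

For a cycle $\eta$ of $\delta\Z^3$, let $\M^\delta_\eta$ give mass $\delta^\beta$ to each vertex of $\eta$. Its total mass is the duration $T$. Let $\lambda^{1,\delta}$ be $\delta^{\beta-3}$ times the restriction of $\lambda^\delta$ to cycles through $0$, which we root at $0$.

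\begin{Lemma}\label{moments}
For $R\ge\delta$ and integers $k$,
\begin{align}
\lambda^\delta\big[\M^\delta_\eta(B_R)^k\big]&\le C(k)R^{k\beta},&&k\ge3;\label{mom}\\
\lambda^{1,\delta}\big[T^k;\ R\le\diam\eta<2R\big]&\le C(k)R^{(k+1)\beta-3},&&k\ge0.\label{mom1}
\end{align}
\end{Lemma}
\begin{proof}
By scaling we may take $\delta=1$. The bound (\ref{mom}) is proved in Appendix \ref{App}. By (\ref{mass}), $\lambda(\Omega_{R,4R})\le C$; for bounded $R$ this is trivial. H\"older's inequality then gives $\lambda[T^{k+1};\Omega_{R,4R}]\le C(k)R^{(k+1)\beta}$ for all $k\ge0$. By translation invariance, the left side of (\ref{mom1}) times the number of vertices in $B_R$ is at most this quantity.
\end{proof}

\section{Subsequential Limits}\label{Compact}
Fix $0<r<R$ and a sequence $\delta_n\to0$. By (\ref{mass}), the masses $\lambda^{\delta_n}(\Omega_{r,R})$ are bounded. The purpose of this section is the following proposition.

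\begin{Proposition}\label{compact}
Along a subsequence, the restrictions of $\lambda^{\delta_n}$ to $\Omega_{r,R}$ converge weakly. If the limit is nonzero, the subsequence can be chosen, and the normalized measures realized as laws of random loops $\eta_n$ and $\xi$ on one probability space, so that a.s.\ $\eta_n\to\xi$, the loop $\xi$ is simple and natural, and $(\eta_n)$ is hittable.
\end{Proposition}

We first describe the paths that resemble a piece of a typical LERW. Let $\gamma_n$ be the LERW of Proposition \ref{LERW}, with mesh $\delta_n$ and radius $5R$. Choose increasing compact sets $\mathcal K_j$ of arcs having the properties in part (i) of that proposition, such that the limit lies in $\mathcal K_j$ with probability at least $1-1/j$. Choose $\eps_n\to0$ larger than the Prokhorov distance between $\gamma_n$ and its limit. Consider the possible values of $\gamma_n$ that are within distance $\eps_n$ of $\mathcal K_j$ and have the property in part (ii) for all $\eps=2^{-i}$, $i\ge j$. Let $\G_n^j$ be the set of lattice translates of their subpaths. Then
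\begin{equation}\label{good}
\lim_{j\to\infty}\limsup_{n\to\infty}\PP[\gamma_n\notin\G_n^j]=0.
\end{equation}
These sets have the following property.
\begin{itemize}
\item[($*$)] For fixed $j$, any paths $\sigma_n\in\G^j_n$ lying in a fixed ball, given for infinitely many $n$, have a subsequence that is hittable and converges to a natural simple arc (possibly a point, with duration $0$).
\end{itemize}
Indeed, along a subsequence the full paths converge to an arc in $\mathcal K_j$, and the translation vectors and the time intervals of the subpaths converge. Since the limit arc is simple, $\sigma_n$ eventually coincides with the translated full path near any point of the limit subarc other than its ends. Hittability at such a point follows from the property in Proposition \ref{LERW} (ii).

Next we root the cycles. With $D=B_{2R}\cap\delta_n\Z^3$, put
\[
\widehat\lambda_n(\eta,x)=\one_{\{\eta\in\Omega_{r,R}\}}\,e^{m^{\delta_n}(\eta,D^c)}\lambda^{\delta_n}_D(\eta,x).
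\]
By Lemma \ref{root}, $\widehat\lambda_n$ is invariant under reversal, and forgetting the root gives the restriction of $\lambda^{\delta_n}$ to $\Omega_{r,R}$. The exponential is bounded by (\ref{big}). For a rooted cycle $\eta$ and $0<u<r$, let $\eta^{(u)}$ be the longest initial part of $\eta$ such that the remaining part has diameter at least $u$.

\begin{Lemma}\label{transfer}
For each $u\in(0,r)$, $\lim_{j\to\infty}\limsup_{n\to\infty}\widehat\lambda_n\{\eta^{(u)}\notin\G^j_n\}=0$.
\end{Lemma}
\begin{proof}
Call a closed walk in $D$ bad if it erases a rooted cycle $\eta\in\Omega_{r,R}$ with $\eta^{(u)}\notin\G_n^j$. By (\ref{rootdef}), Lemma \ref{count}, (\ref{pieces}) and the Cauchy--Schwarz inequality, it suffices to show that the $m^{\delta_n}$-mass of bad walks tends to $0$ in the stated limit.

Walks are given time $\delta_n^2/3$ per step, and times are rounded to multiples of this unit. Fix $\theta>0$. Since $m^{\delta_n}$ converges locally, there are $s,t_1>0$ such that, apart from a set of mass $\theta$, the closed walks in $D$ of diameter at least $r$ have duration at most $t_1$ and have diameter less than $u$ on every time interval of length $3s$. We consider only these walks.

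For $i\ge1$, let $\zeta_i(\omega)$ be the initial part of the loop-erasure of $\omega[0,is]$ formed by steps taken by time $(i-1)s$. Suppose $\omega$ is bad, that the offending cycle is erased at time $t''$, and that the last step of $\eta^{(u)}$ was completed at time $t'$. The rest of the cycle is traced during $[t',t'']$, so $t''-t'>3s$. Choose $i$ with $t'\le(i-1)s$ and $(i+1)s\le t''$. Then $\eta^{(u)}$ is a subpath of $\zeta_i(\omega)$, and so $\zeta_i(\omega)\notin\G_n^j$.

The closed walks of duration at least $(i+1)s$ with a prescribed initial part $\omega[0,is]$ have mass at most $C(s)\delta_n^3\,p(\omega[0,is])$, by the heat kernel bound. Summing over the starting point, the bad walks have mass at most
\begin{equation}\label{bad}
\theta+C(s,R)\sum_{i\le t_1/s}\PP\big[S[0,is]\subset B_{4R},\ \zeta_i(S)\notin\G^j_n\big],
\end{equation}
where $S$ starts at $0$.

On the event $S[0,is]\subset B_{4R}$, let $X_i$ be the conditional probability, given $S[0,is]$, that from time $is$ the walk leaves $B_{5R}$ before visiting $S[0,(i-1)s]$. Put $X_i=1$ otherwise. If the walk leaves in this way, $\zeta_i(S)$ is never erased, and is an initial part of $\gamma_n$. Hence, for every $c>0$, the $i$th probability in (\ref{bad}) is at most
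\[
c^{-1}\PP[\gamma_n\notin\G_n^j]+\PP[X_i<c].
\]
Let $W$ be Brownian motion in $\R^3$. Since planar Brownian motion does not hit points, the line through $W(is)$ parallel to the first axis a.s.\ has positive distance from $W[0,(i-1)s]$. A walk follows a tube of fixed width out of $B_{5R}$ with probability bounded below. The invariance principle therefore gives $\lim_{c\to0}\limsup_n\PP[X_i<c]=0$. Using (\ref{good}), let $n\to\infty$, $j\to\infty$, $c\to0$ and $\theta\to0$, in this order.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compact}]
Let $\check\eta$ be the reversal of a rooted cycle $\eta\in\Omega_{r,R}$. The paths $\eta^{(r/3)}$ and $\check\eta^{(r/3)}$ together cover $\eta$, since otherwise $\diam\eta\le2r/3$. By ($*$), for fixed $j$ the cycles for which both paths belong to $\G_n^j$, taken over all $n$, form a relatively compact set. Lemma \ref{transfer} and invariance under reversal now show that $(\widehat\lambda_n)$ is tight.

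Pass to a convergent subsequence, suppose that the limit is nonzero, and normalize. For $i\ge3$, attach to $\eta$ the mark $J_i\in\N\cup\{\infty\}$, the least $j$ for which $\eta^{(r/i)}$ and $\check\eta^{(r/i)}$ belong to $\G_n^j$. Along a further subsequence the joint laws of $(\eta,(J_i)_{i\ge3})$ converge, and the limiting marks are finite by Lemma \ref{transfer}. Skorokhod's theorem gives a coupling in which a.s.\ $\eta_n\to\xi$ and each mark is eventually constant and finite.

By ($*$) applied to $\check\eta_n^{(r/3)}$, a final part of $\xi$ is a nondegenerate natural simple arc. So the duration $T$ of $\xi$ is positive, and $\diam\xi[t,T]>0$ for each $t<T$. Choose $i$ with $r/i<\diam\xi[t,T]$. Then $\xi|_{[0,t]}$ is a limit of initial parts of $\eta_n^{(r/i)}$. By ($*$) it is a natural simple arc, and those initial parts are hittable at all points other than its ends. As $t<T$ is arbitrary, $\xi$ is a simple loop, and the definitions of a natural loop and of a hittable sequence hold with $\xi(0)$ as the only exceptional point.
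\end{proof}

\section{The Unrooted Loop Measure}\label{Unrooted}
\begin{Theorem}[Unrooted loops]\label{unrooted}
As $\delta\to0$, $\lambda^\delta$ converges locally to a nonzero measure $\mu^0$. It is finite on each $\Omega_{r,R}$, invariant under reversal, and carried by natural simple loops with locally nonpolar trace. Moreover, the following hold.
\begin{enumerate}[label=(\roman*)]
\item The measure $\mu^0$ satisfies (\ref{period}). Every Borel measure on compact sets that is carried by Jordan curves and satisfies (\ref{period}) is the image of $\mu^0$ under taking traces.
\item For every M\"obius transformation $\phi$, $\phi(\mu^0)=\mu^0$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
The factor $e^{-\Lambda(\xi,D^c)}$ is the continuum form of (\ref{restr}). If $a$ is the Gauss linking form of a closed curve outside $D$, then (\ref{period}) says that LERW loops in $D$ and Brownian loops in $D$ have the same total squared linking number with that curve. Both sides may be infinite for some $D$ and $a$.
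\end{Remark}

By Proposition \ref{compact} and a diagonal argument, every sequence of meshes tending to $0$ has a subsequence $(\delta_n)$ along which $\lambda^{\delta_n}$ converges locally. Let $\nu$ be such a limit. It is finite on each $\Omega_{r,R}$, invariant under reversal, and carried by natural simple loops. These loops are locally nonpolar by Lemma \ref{hit}.

\begin{Lemma}\label{limitperiod}
The measure $\nu$ satisfies (\ref{period}). Both sides are finite if $a$ is smooth and closed in a neighborhood of $\overline D$.
\end{Lemma}
\begin{proof}
For open $V\subset D$, let $I(V)$ and $I'(V)$ be the left and right sides of (\ref{period}) for $V$, $a$ and $\nu$. Both increase with $V$. Take open sets $V_1\Subset V_2\Subset V_3\Subset D$. Apply (\ref{dperiod}) to $V_2\cap\delta_n\Z^3$ and the integrals of $a$ along edges, and call the common value of the two sides $I_n$.

There is $r>0$ such that loops in $\overline V_3$ of diameter at most $2r$ have period $0$, and every loop in $\overline V_3$ has $|a(\cdot)|\le CN_r(\cdot)$. By (\ref{pieces}) and (\ref{mass}), $|a(\cdot)|^3$ has bounded integral on both sides of (\ref{dperiod}). So $I_n$ is bounded, and $a(\cdot)^2$ is uniformly integrable. The convergence of $m^{\delta_n}$ gives
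\[
I'(V_1)\le\liminf I_n\le\limsup I_n\le I'(V_3).
\]
For the other side, pass to a subsequence and use the coupling of Proposition \ref{compact}, with $R$ so large that $\overline D\subset B_R$. If $\xi\subset V_1$, then eventually $\eta_n\subset V_2$ and $a(\eta_n)=a(\xi)$, and (\ref{usc}) gives $\limsup m^{\delta_n}(\eta_n,V_2^c)\le\Lambda(\xi,V_1^c)$. If $\eta_n\subset V_2$ infinitely often, then $\xi\subset V_3$, and (\ref{lsc}) with $U=\R^3\sem\overline V_2$ gives $\liminf m^{\delta_n}(\eta_n,V_2^c)\ge\Lambda(\xi,V_3^c)$. By (\ref{restr}), along this subsequence,
\[
I(V_1)\le\liminf I_n\le\limsup I_n\le I(V_3).
\]
This also holds if the limit in Proposition \ref{compact} is zero, by uniform integrability.

Thus $I(V_1)$ and $I'(V_1)$ are finite, $I(V_1)\le I'(D)$, and $I'(V_1)\le I(D)$. As $V_1$ increases to $D$, we have $\Lambda(\xi,V_1^c)\downarrow\Lambda(\xi,D^c)$ for each $\xi\subset D$. Monotone convergence gives $I(D)=I'(D)$. The finiteness claim is the finiteness of $I(V_1)$, applied in a larger set.
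\end{proof}

The next lemma applies Cai's Green's function test to loops weighted by their squared periods. In it we regard $\nu$ as a measure on traces.

\begin{Lemma}\label{unique}
Let $O\subset\R^3$ be open. Let $\nu'$ be a Borel measure on compact sets that is carried by Jordan curves and satisfies (\ref{period}) whenever $D\Subset O$. Then $\nu'=\nu$ on the curves contained in $O$.
\end{Lemma}
\begin{proof}
Let $D\Subset O$ be a connected domain with smooth boundary, and let $a$ be smooth and closed near $\overline D$. Let $\widetilde\nu$ and $\widetilde\nu'$ be $\nu$ and $\nu'$ weighted by $\one_{\{K\subset D\}}a(K)^2e^{-\Lambda(K,D^c)}$. They have the same finite total mass. Let $H$ be compact. For $K\subset D\sem H$ we have $\Lambda(K,(D\sem H)^c)=\Lambda(K,D^c)+\Lambda_D(K,H)$. So (\ref{period}) for $D\sem H$ shows that
\[
K\mapsto\one_{\{H\cap K=\emptyset\}}e^{-\Lambda_D(K,H)}
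\]
has the same integral under $\widetilde\nu$ and $\widetilde\nu'$. Let $\Phi(K)$ be the family of numbers $G_{D\sem K}(x,y)/G_D(x,y)\in[0,1]$, indexed by pairs of distinct rational points of $D$. Averaging over the random set $H$ of Proposition \ref{probe}, we see that $\Phi$ has the same mixed moments under the two measures. Hence $\Phi(\widetilde\nu)=\Phi(\widetilde\nu')$.

We claim that if $K,K'\subset D$ are Jordan curves, $K$ is locally nonpolar, and $\Phi(K)=\Phi(K')$, then $K=K'$. Suppose $K\not\subset K'$. Then $K\sem K'$ is nonpolar, so by Kellogg's theorem it contains a point $z$ that is regular for $K$. Fix a rational $y\in D\sem(K\cup K')$, and let $x\to z$ along rational points. Then $G_{D\sem K}(x,y)\to0$. But $D\sem K'$ is connected, because a set of topological dimension one cannot separate a domain in $\R^3$. So $G_{D\sem K'}(x,y)\to G_{D\sem K'}(z,y)>0$, a contradiction. Thus $K\subset K'$. No Jordan curve properly contains another, and the claim follows.

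Take a Borel set of locally nonpolar Jordan curves in $D$ that carries $\widetilde\nu$, and let $E$ be a Borel subset of it. The Borel map $\Phi$ is injective on $E$, so $\Phi(E)$ is Borel. By the claim, the Jordan curves in $\Phi^{-1}(\Phi(E))$ are exactly those of $E$. Hence $\widetilde\nu'(E)=\widetilde\nu(E)$. As the total masses agree, $\widetilde\nu'=\widetilde\nu$. Removing the weight, we get $\nu'=\nu$ on $\{K\subset D,\ a(K)\ne0\}$.

Countably many such sets cover all Jordan curves $K\subset O$. Indeed, approximate a homeomorphism from $K$ to the unit circle within $1/2$ by a polynomial $P:\R^3\to\mathbb C$ with Gaussian rational coefficients. The form $a=\operatorname{Im}(dP/P)$ is closed on $\{P\ne0\}$, and $|a(K)|=2\pi$. For each $P$, exhaust each component of $O\cap\{P\ne0\}$ by a sequence of relatively compact connected smooth domains. One of them contains $K$.
\end{proof}

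\begin{proof}[Proof of Theorem \ref{unrooted}]
By Lemmas \ref{limitperiod} and \ref{unique} with $O=\R^3$, all subsequential limits induce the same measure on traces. They are invariant under reversal and carried by natural simple loops, so they are equal. This proves the convergence and (i). The limit is nonzero, because the right side of (\ref{period}) is positive for a solid torus and its angular form.

Let $\phi$ be a M\"obius transformation and $O=\R^3\sem\{\phi(\infty)\}$. If $D\Subset O$, then $\phi^{-1}(D)$ is bounded, and closed forms pull back to closed forms. By the M\"obius invariance of $\mlp$, $\phi(\mu^0)$ satisfies (\ref{period}) for such $D$. Lemma \ref{unique} and (\ref{cov}) give $\phi(\mu^0)=\mu^0$ on loops in $O$. In particular $\mu^0$ is invariant under similarities. Its loops have zero volume, so translation invariance and Fubini's theorem show that the loops through any given point form a null set. Applying this to $\phi(\infty)$ and $\phi^{-1}(\infty)$ completes the proof of (ii).
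\end{proof}

\section{Rooted Loop Measures and the Two-Sided Curve}\label{Rooted}
We now sample roots from the content measure. Formulas (\ref{one}) and (\ref{two}) below are the three-dimensional counterparts of the decompositions in \cite[Theorems 4.1 and 4.2]{Zhan}.

\begin{Theorem}[Rooted loops]\label{rooted}
There is a measure $\mu^1_0$ on natural simple loops rooted at $0$ such that, with $\mu_z^1$ its translate by $z$,
\begin{equation}\label{one}
\mu^0(d\xi)\,\M_\xi(dz)=\mu^1_z(d\xi)\,dz.
\end{equation}
It has the following properties.
\begin{enumerate}[label=(\roman*)]
\item For $r>0$, $\mu^1_0\{\diam\xi\ge r\}<\infty$. If $f$ is bounded, continuous, and vanishes on loops of diameter less than $r$, then $\lambda^{1,\delta}[f]\to\mu^1_0[f]$.
\item For every $t\in\R$, $\T_t(\mu^1_0)=\mu_0^1$.
\item If $\phi$ is a M\"obius transformation and $z,\phi(z)\in\R^3$, then $\phi(\mu^1_z)=|\phi'(z)|^{3-\beta}\mu^1_{\phi(z)}$.
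\item There are $C_2\in(0,\infty)$ and probability measures $\nu^\#_{z\rt w}=\nu^\#_{w\rt z}$ on simple loops through distinct points $z,w\in\R^3\cup\{\infty\}$, such that $\phi(\nu^\#_{z\rt w})=\nu^\#_{\phi(z)\rt\phi(w)}$ for all M\"obius transformations $\phi$, and
\begin{equation}\label{two}
\mu^1_z(d\xi)\,\M_\xi(dw)=C_2\,|z-w|^{-2(3-\beta)}\,\nu^\#_{z\rt w}(d\xi)\,dw,\qquad z\in\R^3.
\end{equation}
\item For $k\ge2$, the measures $\lambda^\delta[(\M^\delta_\eta)^{\otimes k}]$ converge vaguely to $\mu^0[\M_\xi^{\otimes k}]$ on the set of $k$-tuples of distinct points. For $k=2,3$ the limits have the densities in Theorem \ref{main} (iii).
\end{enumerate}
\end{Theorem}

\begin{Theorem}[Two-sided curve]\label{twosided}
Let $Y$ have the law $\nu^\#_{\infty\rt0}$ and the natural parametrization with $Y(0)=0$. Then $Y$ is defined on $\R$, is self-similar of index $1/\beta$, and has stationary increments. The law of its trace, with $\infty$ added, is invariant under $\iota$ and under orthogonal maps. As $\delta\to0$, the linearly interpolated process $t\mapsto\delta Z_{t\delta^{-\beta}}$ converges in law to $Y$, uniformly on compact time intervals.
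\end{Theorem}

\begin{proof}[Proof of Theorem \ref{rooted}]
(i) Fix a continuous compactly supported $g\ge0$ with $\int g=1$, and define
\begin{equation}\label{palm}
\mu^1_0[f]=\int\mu^0(d\xi)\int_0^Tg(\xi(t))\,f(\T_t\xi)\,dt.
\end{equation}
Suppose first that $f$ is bounded and continuous, and vanishes unless the diameter lies in a compact subset of $(0,\infty)$. The inner integral is then continuous in $\xi$, is at most $CT$, and vanishes outside some $\Omega_{r,R}$. By (\ref{mom}), $T$ is uniformly integrable on $\Omega_{r,R}$ under the measures $\lambda^\delta$. In particular (\ref{palm}) is finite. The joint measure of $(\xi(t),\T_t\xi)$ under $\mu^0(d\xi)\,dt$ is invariant under translations of its first coordinate, so it is a product with Lebesgue measure. This is (\ref{one}).

In (\ref{palm}), replace $\mu^0$ by $\lambda^\delta$ and the time integral by its Riemann sum over the vertices. By translation invariance the result is $\lambda^{1,\delta}[f]\cdot\delta^3\sum_{z\in\delta\Z^3}g(z)$. Theorem \ref{unrooted} and uniform integrability give $\lambda^{1,\delta}[f]\to\mu^1_0[f]$. By (\ref{mom1}), $\lambda^{1,\delta}\{\diam\eta\ge L\}\le CL^{\beta-3}$. This bound passes to $\mu^1_0$, and it removes the upper restriction on the diameter.

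(ii) The measure $\lambda^{1,\delta}$ is invariant under $\T_t$ for $t\in\delta^\beta\Z$. Apply (i).

(iii) Apply $\phi$ to both sides of (\ref{one}). The measure $\mu^0$ is invariant, the content measure acquires the factor $|\phi'|^\beta$, and Lebesgue measure acquires the factor $|\phi'|^3$. This gives the identity for almost every $z$. Test it against a bounded continuous function of unparametrized loops in $\R^3\cup\{\infty\}$ that vanishes on loops of small spherical diameter. Since $\mu^1_z$ is a translate of $\mu^1_0$, both sides are continuous in $z$ by (i) and dominated convergence. So the identity holds for every $z$.

(v) We prove the convergence here, and compute the densities after (iv). Let $f$ be continuous with compact support in the distinct $k$-tuples of $B_R$. Loops of small diameter do not contribute to its integral. For loops of diameter at least $L$, Lemma \ref{moments} and the Cauchy--Schwarz inequality give
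\begin{equation}\label{large}
\lambda^\delta\big[\M^\delta_\eta(B_R)^k;\diam\eta\ge L\big]^2\le\lambda^\delta\big[\M^\delta_\eta(B_R);\diam\eta\ge L\big]\,\lambda^\delta\big[\M^\delta_\eta(B_R)^{2k-1}\big]\le C(k,R)L^{\beta-3}.
\end{equation}
For the other loops we use Theorem \ref{unrooted}, with uniform integrability supplied by (\ref{mom}). So the measures converge, and the limit is locally finite.

(iv) Let $\mu^1_\infty=\iota(\mu^1_0)$. If $\psi$ is a similarity, then $\iota\circ\psi\circ\iota$ fixes $0$, with scale factor $1/|\psi'|$ there. By (iii), $\mu_\infty^1$ is invariant under isometries, and is multiplied by a constant under dilations. By (\ref{one}) and the local finiteness just proved, $\mu_0^1[\M_\xi(V)]<\infty$ for compact $V\not\ni0$. So the translation invariant measure $\mu^1_\infty[\M_\xi]$ is $C_2$ times Lebesgue measure, for some $C_2\in(0,\infty)$. As in (i), there is a probability measure $\nu^\#$ on loops through $\infty$ and $0$ such that
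\begin{equation}\label{infty}
\mu^1_\infty(d\xi)\,\M_\xi(dw)=C_2\,(w+\nu^\#)(d\xi)\,dw.
\end{equation}
This formula determines $\nu^\#$, which is therefore invariant under dilations and orthogonal maps. These generate the M\"obius transformations that fix $0$ and $\infty$. So we may define $\nu^\#_{z\rt w}=\phi(\nu^\#)$ for any $\phi$ with $\phi(\infty)=z$ and $\phi(0)=w$.

Applying $\iota$ to (\ref{infty}) and using (\ref{cov}) gives (\ref{two}) for $z=0$, and translation gives the general case. By (\ref{one}) and (\ref{two}), $\nu^\#_{z\rt w}$ is the conditional law of $\xi$ given $(z,w)$ under $\mu^0(d\xi)\M_\xi(dz)\M_\xi(dw)$. This measure is symmetric in $z$ and $w$. Hence $\nu^\#_{z\rt w}=\nu^\#_{w\rt z}$ for almost every pair, and then for every pair by M\"obius invariance.

It remains to compute the densities in (v). For $k=2$, use (\ref{one}) and (\ref{two}). For $k=3$, recall that $|\phi(z)-\phi(w)|^2=|\phi'(z)||\phi'(w)||z-w|^2$. With (\ref{cov}), this shows that the two measures
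\[
\prod_{i<j}|z_i-z_j|^{-\beta}\,\mu^0[\M_\xi^{\otimes3}](dz_1\,dz_2\,dz_3),\qquad\prod_{i<j}|z_i-z_j|^{-3}\,dz_1\,dz_2\,dz_3
\]
are M\"obius invariant. (Neither charges the triples containing a given point.) They are nonzero Radon measures on the distinct triples of $\R^3\cup\{\infty\}$, and the M\"obius group acts transitively on these triples. So they are proportional. This is the classical argument of Polyakov \cite{Pol}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twosided}]
The invariance of the trace, including invariance under dilations, is contained in Theorem \ref{rooted} (iv). The total content of each arm is positive and has a scale invariant law, so it is infinite. Hence $Y$ is defined on $\R$, and it is self-similar by (\ref{cov}).

For stationarity we follow \cite[Corollary 4.7]{Zhan}. Let $f\ge0$, let $s\in\R$, and let $g$ be as in (\ref{palm}). Using (\ref{infty}), the substitution $t\mapsto t-s$, and (\ref{infty}) again,
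\begin{align*}
C_2\,\EE[f(\T_sY)]&=\int\mu^1_\infty(d\xi)\int_\R g(\xi(t-s))f(\T_t\xi)\,dt\\
&=C_2\int\EE[g(w+Y(-s))f(Y)]\,dw=C_2\,\EE[f(Y)].
\end{align*}

We turn to the convergence. Fix a nonzero continuous $h\ge0$ supported in $\{2\le|w|\le3\}$. Let $P^\delta$ be the probability measure proportional to $h(w)\lambda^{1,\delta}(d\eta)\M^\delta_\eta(dw)$. It converges weakly to the probability measure $P$ proportional to $h(w)\mu^1_0(d\xi)\M_\xi(dw)$. This follows from Theorem \ref{rooted} (i) and (\ref{mom1}); large loops are negligible by (\ref{large}) with $k=2$, after averaging the root over $B_1$. Under $P$ the conditional law of $\xi$ given $w$ is $\nu^\#_{0\rt w}$.

We claim that
\begin{equation}\label{tv}
\lim_{\rho\to0}\limsup_{\delta\to0}d_{\mathrm{TV}}\big(\rho\text{-arms of }\eta\text{ under }P^\delta,\ \rho\text{-arms of }\delta Z\big)=0.
\end{equation}
Let $0<\eps<u<1/2$. Travel around $\eta$ from $w$ to $w$. Let $\sigma$ be the part between the first and last vertices in $B_\eps$, and let $\zeta$ be the rest, including these two vertices. Since the limit loop is simple,
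\begin{equation}\label{stay}
\lim_{\eps\to0}\limsup_{\delta\to0}P^\delta[\sigma\not\subset B_u]=0.
\end{equation}
Given $w$ and $\zeta$, the law of $\sigma$ is proportional to $W'(\sigma)=p(\sigma)F_{\zeta^c}(\sigma\sem\zeta)$, on all self-avoiding paths through $0$ that join the ends of $\zeta$ and otherwise avoid $\zeta$.

Let $A$ be the lattice component of $B_1\sem\zeta$ containing $0$. For small $\delta$ it contains the vertices of $B_{\eps/2}$. It is simply connected, because $\zeta$ is connected and leaves $B_1$. Let $W(\sigma)=p(\sigma)F_A(\sigma\sem\zeta)$ if $\sigma\sem\zeta\subset A$, and $W(\sigma)=0$ otherwise. Then $W\le W'$ always, and (\ref{big}) gives $W\ge e^{-Cu}W'$ when $\sigma\subset B_u$. Hence the normalized versions of $W$ and $W'$ are within total variation distance $Cu+P^\delta[\sigma\not\subset B_u\mid w,\zeta]$. (If $W\equiv0$, this conditional probability is $1$.) Proposition \ref{Lawler} applies to $W$. The distance in (\ref{tv}) is therefore at most
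\[
Cu+P^\delta[\sigma\not\subset B_u]+C(\rho/\eps)^b.
\]
Letting $\delta,\rho,\eps,u$ tend to $0$ in this order and using (\ref{stay}) proves (\ref{tv}).

Next, magnify $\xi$ by a factor $L$. Given $w$, the curve $L\xi(L^{-\beta}\cdot)$ has the law $\nu^\#_{0\rt Lw}$. This is the image of the law of $Y$ under $z\mapsto\iota(\iota(z)+\iota(Lw))$. As $L\to\infty$, these maps tend to the identity locally uniformly, together with their derivatives. By (\ref{cov}), $L\xi(L^{-\beta}\cdot)$ converges in law to $Y$, uniformly on compact time intervals.

Finally, fix $t_0,\theta>0$, and choose $R$ such that $Y[-t_0,t_0]\subset B_{R/2}$ with probability greater than $1-\theta$. Sample $\eta$ from $P^{\delta/L}$. Then $L\eta(L^{-\beta}\cdot)$ is a path on $\delta\Z^3$ with time $\delta^\beta$ per edge, and it converges in law to $Y$ as $\delta\to0$ and then $L\to\infty$. By (\ref{tv}), it can be coupled with $\delta Z$ so that their $R$-arms agree with probability tending to $1$ in the same limit. The two paths then agree on $[-t_0,t_0]$ with limiting probability at least $1-\theta$. Since $\theta$ is arbitrary, the proof is complete.
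\end{proof}

\section{Erased Loops and the Uniform Spanning Tree}\label{Tails}
\begin{proof}[Proof of Theorem \ref{tail}]
Let $\gamma$ be a self-avoiding path from $0$ to a neighbor $e$. Run Wilson's algorithm \cite{Wil} from $0$ and $e$ in a finite set $D\supset\gamma$ with wired boundary. The tree contains $\gamma$ exactly when the two branches form $\gamma$ together with a path $\tau$ from a vertex of $\gamma$ to the boundary that otherwise avoids $\gamma$. For given $\tau$, this has probability $p(\gamma)p(\tau)F_D(\gamma\cup(\tau\cap D))$. Summing over $\tau$ gives
\[
p(\gamma)F_D(\gamma)\sum_{x\in\gamma}\PP^x[S\text{ leaves }D\text{ before returning to }\gamma].
\]
As $D\uparrow\Z^3$, the wired trees converge to the uniform spanning tree \cite{Pem}, and this expression tends to $6\lambda(\eta)\Cp(\eta)$, where $\eta$ is $\gamma$ followed by the edge from $e$ to $0$. If $e$ is chosen uniformly, the cycle therefore has the law $\one_{\{0\in\eta\}}\Cp(\eta)\lambda(\eta)$. With $\delta=n^{-1/\beta}$, we get
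\begin{equation}\label{ust}
n^{2/\beta-1}\,\PP[\ell\ge n]=\lambda^{1,\delta}\big[\delta\Cp(\eta);\ T\ge1\big].
\end{equation}

We have $\delta\Cp(\eta)\le C\diam\eta$. By (\ref{mom1}) with $k=0$ and $k=1$, the cycles with $R\le\diam\eta<2R$ contribute at most $C\min(R^{\beta-2},R^{2\beta-2})$ to (\ref{ust}). Since $1<\beta<2$, this is summable over dyadic $R$. So we may insert a continuous cutoff that confines the diameter to a compact subset of $(0,\infty)$, with an error that is small uniformly in $\delta$.

Now average over the root as in the proof of Theorem \ref{rooted} (i). Every sequence of meshes has a subsequence with the coupling of Proposition \ref{compact}, and in that coupling $\delta\Cp(\eta)\to\cp(\xi)$ by Lemma \ref{hit}. The set $\{T=1\}$ is $\mu^0$-null: by scale invariance the disjoint sets $\{T=t\}$ all have the same measure, and $\mu^0$ is $\sigma$-finite. Hence (\ref{ust}) converges to
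\[
C_*=\mu^1_0[\cp(\xi);\ T\ge1]<\infty.
\]
This is positive, because the loops are nonpolar and $\mu_0^1$ is nonzero and scale covariant.

For the erased loops, use (\ref{lasso}) with $D=\Z^3$ and $q=sp$, $0<s<1$. Summing over translates and reversing the walks counted by $h^{sp}$,
\[
(1-s)\sum_ts^t\,\PP[\text{step }t\text{ erases a translate of }\eta]=\lambda^{sp}(\eta)\sum_{x\in\eta}(1-s)\sum_{t\ge0}s^t\,\PP^x[S[1,t]\cap\eta=\emptyset].
\]
As $s\uparrow1$, this tends to $\lambda(\eta)\Cp(\eta)$. By the Hardy--Littlewood Tauberian theorem, the Ces\`aro means have the same limit. There are finitely many translation classes of cycles of length less than $N$, and at most $t/N$ longer cycles are erased in $t$ steps. So we may sum over classes. Each class has $|\eta|$ members through $0$, and hence
\[
\lim_{t\to\infty}\frac{E_n(t)}t=\sum_{\eta\ni0,\ |\eta|\ge n}\frac{\lambda(\eta)\Cp(\eta)}{|\eta|}=\EE[\ell^{-1};\ \ell\ge n].
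\]
This is the relation found in \cite{DD}. Summation by parts and the first asymptotic formula show that the right side is asymptotic to $\frac{2/\beta-1}{2/\beta}\,C_*n^{-2/\beta}$.
\end{proof}

\begin{Remark}
A bounded continuous function of the loop may be inserted in (\ref{ust}). Thus the cycle formed by adding a uniformly chosen edge at $0$, conditioned on $\ell\ge n$ and rescaled by $n^{-1/\beta}$, converges in the natural parametrization to the law $C_*^{-1}\one_{\{T\ge1\}}\cp(\xi)\,\mu^1_0(d\xi)$.
\end{Remark}

\appendix
\section{A Multi-Point Estimate for Cycles}\label{App}
We prove (\ref{mom}) with $\delta=1$. The following lemma is a version for cycles of an estimate of Barlow and Masson \cite{BM} for paths.

\begin{Lemma}\label{multi}
Let $z_1,\dots,z_k\in\Z^3$ be distinct, $k\ge2$. With indices modulo $k$, put $l_i=|z_{i+1}-z_i|$ and $d_i=\min(l_{i-1},l_i)$. The cycles that visit $z_1,\dots,z_k$ in this cyclic order have $\lambda$-mass at most $C^k\prod_il_i^{-1}d_i^{\beta-2}$.
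\end{Lemma}
\begin{proof}
Such a cycle $\eta$ is a concatenation of self-avoiding paths $\gamma_i$ from $z_i$ to $z_{i+1}$. Let $r_i=d_i/40$ and $U_i=B(z_i,4r_i)$. Let $\alpha_i$ and $\alpha_i'$ be the initial parts of $\gamma_i$ and of the reversal of $\gamma_{i-1}$, up to the first exit from $B(z_i,r_i)$. Put
\[
Q_i=\one_{\{\alpha_i\cap\alpha'_i=\{z_i\}\}}\exp\big(-m_{U_i}(\alpha_i,\alpha_i')\big).
\]
For a possible value $\alpha$ of $\alpha_i$, let $e_i(\alpha)$ be the probability that a walk from its tip leaves $U_i$ before returning to $\alpha$. Then $\pi_i(\alpha)=p(\alpha)F_{U_i}(\alpha)e_i(\alpha)$ is the law of the corresponding initial part of the LERW from $z_i$ to $\partial U_i$. If $r_i<10$, we instead let $\alpha_i$ and $\alpha_i'$ be the single vertex $z_i$, and put $Q_i=e_i=\pi_i=1$.

First,
\begin{equation}\label{sub}
\lambda(\eta)\le\prod_ip(\gamma_i)F(\gamma_i)\prod_iQ_i.
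\end{equation}
Indeed, a closed walk that meets exactly $j\ge1$ of the paths $\gamma_i$ is counted once in $\log F(\eta)$ and $j$ times in $\sum_i\log F(\gamma_i)$. Consecutive balls $U_i$ are disjoint, so it is subtracted in at most $j/2$ of the terms $\log Q_i$.

Second, prescribe the two ends $\alpha=\alpha_i$ and $\alpha'=\alpha'_{i+1}$ of $\gamma_i$. The sum of $p(\gamma_i)F(\gamma_i)$ is then $p(\alpha)p(\alpha')F(\alpha\cup\alpha')$ times the weight of the walks between the two tips that otherwise avoid $\alpha\cup\alpha'$. Split these walks at the first exit from $U_i$ and the last entrance to $U_{i+1}$, omitting the split at a trivial end. Since $G(x,y)\le C/|x-y|$, their weight is at most $Cl_i^{-1}e_i(\alpha)e_{i+1}(\alpha')$. Also $F(\alpha\cup\alpha')\le F(\alpha)F(\alpha')$. For a nontrivial end, $F(\alpha)\le CF_{U_i}(\alpha)$ by (\ref{big}), and for a trivial one $F(\alpha)=G(0,0)$. So the sum is at most $Cl_i^{-1}\pi_i(\alpha)\pi_{i+1}(\alpha')$.

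By (\ref{sub}), it remains to prove that, when $r_i\ge10$,
\begin{equation}\label{junction}
\sum_{\alpha,\alpha'}\pi_i(\alpha)\pi_i(\alpha')Q_i(\alpha,\alpha')\le Cr_i^{\beta-2}.
\end{equation}
If $\alpha\cap\alpha'=\{z_i\}$, then $\pi_i(\alpha')Q_i=p(\alpha')F_{U_i\sem\alpha}(\alpha'\sem\{z_i\})e_i(\alpha')$. This is the probability that the walk from $z_i$, stopped on leaving $U_i$, has a loop-erasure beginning with $\alpha'$, and avoids $\alpha$ from time $1$ until its last visit to the tip of $\alpha'$. For fixed $\alpha$ these events are disjoint. Each implies that the walk leaves $B(z_i,r_i)$ before returning to $\alpha$.

Moreover, a walk that has left $U_i$ never hits $\alpha$ with probability bounded below. The infinite LERW begins with $\alpha$ with probability $p(\alpha)F(\alpha)$ times the escape probability from its tip, and this is therefore at least $c\,\pi_i(\alpha)$. Now (\ref{junction}) follows from Proposition \ref{LERW} (iii).
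\end{proof}

\begin{proof}[Proof of (\ref{mom})]
Consider $j\ge2$ distinct points of $B_R$. In Lemma \ref{multi}, use $d_i^{\beta-2}\le l_{i-1}^{\beta-2}+l_i^{\beta-2}$ and expand the product. In each term, every $l_i$ has an exponent of at least $2\beta-5>-3$, and the exponents add up to $j(\beta-3)$. Fix $z_1$, and restrict to $L\le\max_il_i<2L$. Replace the largest $l_i$ by $L$, and sum the other $j-1$ differences freely over $B_{2L}\sem\{0\}$. The result is at most $C(j)L^{j(\beta-3)+3(j-1)}=C(j)L^{j\beta-3}$.

Now let $k\ge3$ and $2\le j\le k$. Since $k\beta>3$, summing over dyadic $1\le L\le2R$, over $z_1\in B_R$ and over the cyclic orders gives at most $C(k)R^{k\beta}$. For $j=1$, the cycles through a given vertex have total mass at most $G(0,0)$, by (\ref{lasso}) with $v=x$. They contribute at most $CR^3\le CR^{k\beta}$. Expanding $\#(\eta\cap B_R)^k$ according to the number $j$ of distinct points proves (\ref{mom}).
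\end{proof}

\end{document}
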